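\documentstyle[12pt]{article}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\ra}{\rightarrow}
\newcommand{\qed}{\hspace*{\fill}\rule{3mm}{3mm}\quad}
\newcommand{\Pf}{\noindent {\em Proof.} }
\newcommand{\Rk}{\noindent {\em Remark.} }
\newcommand{\sect}[1]{\section{#1} \setcounter{equation}{0}}
\renewcommand{\theequation}{\thesection.\arabic{equation}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\diam}{{\rm diam}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\cells}{{\rm cells}}
\newcommand{\N}{{\cal N}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}

\begin{document}

\title{Conjugate Radius, Geodesic Loops and Betti Numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M^n$ be a closed manifold with conjugate radius at least $1$, and let $\sigma$ be the integral over $M$ of the number of geodesic loops of length less than $1$. With no curvature hypothesis, we show that the total Betti number over any field is at most $C(n)\sigma\log^n(2+\sigma)$, and that $M$ is dominated by a complex with this many cells. The order of the bound is sharp in even dimensions. As a consequence, the Ricci curvature bound in Wei's Betti number estimate can be replaced by a volume bound at a single scale. We also give estimates which keep the Ricci bound and drop the conjugate radius.
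\end{abstract}

\sect{Introduction}

Throughout, $M$ is a closed connected Riemannian manifold of dimension $n\geq2$. Gromov \cite{g1} bounded the total Betti number of $M$ in terms of the diameter and a lower bound for sectional curvature. A lower bound for Ricci curvature is not enough, even in the absence of collapse \cite{sy,p1}. Wei found that it becomes enough when conjugate points are kept away.

\begin{theo}[Wei \cite{w}] \label{wei}
If $\Ric_M\geq(n-1)H$, the conjugate radius is $\geq r_0$ and $\diam(M)\leq D$, then $\sum_i b^i(M)\leq C(n,H,r_0,D)$.
\end{theo}

We show that behind this theorem there is an inequality in which neither curvature nor diameter appears. Let $\cells(M)$ be the least number of cells of a CW complex $\Phi$ which dominates $M$, meaning that the identity of $M$ factors through $\Phi$ up to homotopy. Then
\[
\sum_i b^i(M;F)\leq\cells(M)
\]
for every field $F$, and $\pi_1(M)$ is generated by at most $\cells(M)$ elements. Let $L(x,s)$ be the number of geodesic loops at $x$ of length $<s$, the constant loop included.

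\begin{theo}[Curvature-free Betti number estimate] \label{main}
Let $M^n$ have conjugate radius $\geq r_0$, and put
\[
\sigma=r_0^{-n}\int_M L(x,r_0)\,d\vol(x).
\]
Then
\be \label{est}
\sum_i b^i(M;F)\leq\cells(M)\leq C(n)\,\sigma\log^n(2+\sigma).
\ee
\end{theo}

\Rk For even $n$ there are manifolds with $\sigma\ra\infty$ whose total Betti number is at least $c(n)\sigma\log^n\sigma$, so the order of (\ref{est}) cannot be improved. For odd $n$ our examples give $c(n)\sigma\log^{n-1}\sigma$, and we do not know which power of the logarithm is correct. See \S5. The constant $C(n)$ is not effective.

\medskip

The next statement has the same form as Theorem~\ref{wei}.

\begin{theo} \label{volume}
Let $M^n$ have conjugate radius $\geq r_0$. Suppose that for every $x$ the ball of radius $r_0$ in $T_xM$, with the metric pulled back by $\exp_x$, has volume $\leq Vr_0^n$, where $V\geq2$. If $M$ is covered by $N$ balls of radius $r_0/10$, then
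\[
\cells(M)\leq C(n)\,NV\log^nV .
\]
If $\diam(M)\leq D$, then $\cells(M)\leq(C(n)V)^{2+10D/r_0}$.
\end{theo}

\begin{coro} \label{ricci}
In Theorem~\ref{wei} let $H\leq0$ and $\rho=\min\{r_0,|H|^{-1/2}\}$. Then $\cells(M)\leq C(n)(1+V_H(D)/\rho^n)$, where $V_H(D)$ is the volume of a ball of radius $D$ in the simply connected space of curvature $H$.
\end{coro}

The method also applies when the Ricci bound is kept and the conjugate radius is replaced by a topological condition.

\begin{theo} \label{noconj}
Let $\Ric_M\geq-(n-1)$ and $\diam(M)\leq D$.

(a) If $M$ is aspherical, then $\cells(M)\leq C(n)e^{(n-1)D}$.

(b) Let $\varphi$ be a function on $(0,1]$ with $0<\varphi(s)\leq s$. Suppose that, for all $x$ and $s$, the ball of radius $\varphi(s)$ about a lift of $x$ in the universal cover of $B_x(1)$ is contractible in the concentric ball of radius $s$. Then $\cells(M)\leq C(n,\varphi)e^{(n-1)D}$.
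\end{theo}

Theorem~\ref{wei} was extended by Petersen, Wei and Ye \cite{pwy} to metrics with a bounded weak norm, which they showed can be smoothed to metrics of bounded curvature. Smoothing is also the method in the study of Ricci bounded covering geometry \cite{hkrx}. These arguments need the metric to be almost Euclidean on small balls of local covers. Theorem~\ref{volume} asks for nothing of the kind. For instance, it applies uniformly to the nonpositively curved smoothings of a flat surface with cone angles $4\pi$, and to their products with short circles. In Theorem~\ref{noconj}, condition (b) holds when the local covers have almost maximal volume \cite{p2}. By \cite{p1} it cannot be replaced by a lower bound on their volume. Part (a) should be compared with the finiteness theorem of Kapovitch and Wilking \cite{kw} for fundamental groups modulo nilpotent subgroups, from which one can derive a Betti number bound with unspecified dependence on $D$. See \cite{q} for a recent estimate under a lower Ricci bound and an upper curvature bound.

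Theorem~\ref{main} improves the known estimates even without collapse. If $r_0$ is the injectivity radius, then $L\equiv1$ and $\sigma=\vol(M)/r_0^n$. Betti number estimates in this setting go back to Gromov \cite[6.4.C]{g2}, whose covering argument loses a factor $\exp(C\sqrt{\log\sigma})$. Chen \cite{ch} recently bounded $\cells(M)$ by $C(1+\sigma)^{n+1}\exp(C\sqrt{\log(1+\sigma)})$. For the simplicial volume, at scales below the systole, Zhang \cite{z} obtained an estimate with the factor $\log^n$ by means of padded partitions.

Our main tool is a local estimate, Proposition~\ref{local}. It says that the short loops at a point contribute a bounded amount of topology at any scale where their number doubles in a bounded way. It rests on the theorem of Breuillard, Green and Tao \cite{bgt} on approximate local groups; see \cite{wa} for another use of their nilprogressions in collapsing theory. To pass from local to global we use Gromov's nested coverings \cite{g1}, in the homotopy form due to Weiss \cite{ws}. The scale is chosen separately at each point, in the spirit of Gromov's admissible balls \cite{g2}, but by counting loops instead of measuring volume. The doubling constant then depends only on $n$, which is why the ineffective theorem of \cite{bgt} can give a sharp order of growth. The covering itself is obtained by removing balls of random radii, an idea of Linial and Saks \cite{ls} and Bartal \cite{ba}.

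\sect{Short loops and their nerves}

We work in a setting that includes both tangent balls and local covers. It is an abstract form of Gromov's short homotopy classes \cite{bk}. All balls are open and all paths are piecewise smooth.

\medskip

\noindent {\em Definition}. An {\em unwinding} of $M$ of size $R\in(0,\infty]$ assigns to each $x\in M$ a connected Riemannian $n$-manifold $W_x$ with base point $1_x$, and a local isometry $\pi_x:(W_x,1_x)\ra(M,x)$, with the following properties.

(U1) Every path $a$ from $x$ of length $<R$ has a lift starting at $1_x$. We write $[a]$ for the endpoint of the lift.

(U2) If $a$ ends where $b$ and $b'$ start, $ab$ and $ab'$ have length $<R$, and $[b]=[b']$, then $[ab]=[ab']$.

\medskip

Let $W_x(s)$ be the ball of radius $s$ about $1_x$. A point $\alpha\in W_x(R)$ over $y$ is called an {\em arrow} from $x$ to $y$, of length $|\alpha|=d(1_x,\alpha)$. By (U2) and uniqueness of lifts, $[a][b]=[ab]$ defines an associative product as long as the lengths add up to less than $R$. Arrows of length $<R/3$ have inverses of the same length, given by reversing paths. Hence, if $\alpha$ goes from $x$ to $y$ and $|\alpha|+s\leq R/3$, left multiplication by $\alpha$ maps $W_y(s)$ bijectively onto the ball of radius $s$ about $\alpha$. This map commutes with the projections and is a local isometry. Note also that $\pi_x$ maps $W_x(s)$ bijectively onto $B_x(s)$ if $s$ is less than $R$ and the injectivity radius of $M$.

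Let $\Gamma_x(s)$ be the set of arrows from $x$ to $x$ of length $<s$, and put $L(x,s)=\#\Gamma_x(s)$. For tangent balls this agrees with the notation of \S1.

In \S\S2--4 we fix an unwinding and a number $r>0$ such that

\medskip

(C) there are radii $0=R_0<R_1<\cdots<R_{n+1}\leq R/10-r$, with $R_k+r\leq R_{k+1}$, such that $W_x(R_k+r)$ is contractible in $W_x(R_{k+1})$ for all $x$ and $0\leq k\leq n$.

\medskip

For a map $f:X\ra Y$ of CW complexes, let $c(f)$ be the least number of cells of a complex through which the restriction of $f$ to the $n$-skeleton factors up to homotopy. By cellular approximation $c(gfh)\leq c(f)$. Also $c$ is subadditive over disjoint unions.

A semi-simplicial complex $X$ will mean a sequence of $\Delta$-complexes $X_p$, $p\geq0$, with simplicial face maps $X_p\ra X_{p-1}$ obeying the usual identities. Its realization $|X|$ is glued from the products $\Delta^p\times X_p$. The following is a version of the argument in \cite{ws}.

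\begin{lem} \label{filt}
Let $X^0\ra X^1\ra\cdots\ra X^{n+1}$ be simplicial maps of semi-simplicial complexes. Then
\[
c(|X^0|\ra|X^{n+1}|)\leq\sum_{p=0}^n c_p,\qquad c_p=c(X_p^{n-p}\ra X_p^{n-p+1}).
\]
\end{lem}
\Pf Put $Y=|X^{n+1}|$. Let $T_p^l$ be the $n$-skeleton of the part of $|X^l|$ built from $X^l_0,\ldots,X^l_p$, with $T^l_{-1}=\emptyset$. We show by induction on $p$ that $T_p^{n-p}\ra Y$ factors up to homotopy through a complex $\Phi_p$ with at most $c_0+\cdots+c_p$ cells. The case $p=n$ is the lemma.

Let $l=n-p$ and let $S$ be the $l$-skeleton of $X_p^l$, so that $T_p^l=T_{p-1}^l\cup(\Delta^p\times S)$. The map $S\ra X_p^{l+1}$ is homotopic, inside the $(l+1)$-skeleton, to a composite of cellular maps $S\ra\Psi\ra X_p^{l+1}$, where $\Psi$ has dimension $\leq l$ and at most $c_p$ cells. The product of $\partial\Delta^p$ with this $(l+1)$-skeleton maps into $T=T_{p-1}^{l+1}$. So we can form $Z=T\cup(\Delta^p\times\Psi)$, which maps to $Y$.

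The map $T_{p-1}^l\ra T$ extends to $T_p^l\ra Z$: on $\Delta^p\times S$, run the homotopy inside $T$ along a collar of $\partial\Delta^p$, and use $S\ra\Psi$ over the remaining smaller simplex. The composite $T_p^l\ra Z\ra Y$ is homotopic to the given map. By induction $T\ra Y$ factors up to homotopy through a cellular map $T\ra\Phi_{p-1}$. By homotopy extension, $Z\ra Y$ factors up to homotopy through $\Phi_p=\Phi_{p-1}\cup_TZ$, which has at most $c_p$ new cells.
\qed

\medskip

\noindent {\em Definition}. A {\em system} $E$ consists of a set of objects, each lying over a point of $M$, and a set of {\em members}. A member is a triple $(z,\alpha,z')$, where $z,z'$ are objects and $\alpha$ is an arrow of length $<r$ between the underlying points. We require that all $(z,1,z)$ are members, and that $(z',\alpha^{-1},z)$ is a member whenever $(z,\alpha,z')$ is. The {\em nerve} $\N E$ is the $\Delta$-complex whose $k$-simplices are the families of members $(z_i,\alpha_{ij},z_j)$, $0\leq i,j\leq k$, with $\alpha_{ij}\alpha_{jl}=\alpha_{il}$. For $E\subset E'$ we write $c(E,E')=c(\N E\ra\N E')$.

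\medskip

A subset of $\Gamma_x(r)$ is {\em symmetric} if it contains $1$ and is closed under inversion. We regard such a set as a system with one object. For $s\leq r$, let $E(s)$ be the system whose objects are the points of $M$ and whose members are all arrows of length $<s$.

\begin{lem} \label{retract}
(i) For all small $\eta>0$ we have $\cells(M)\leq c(E(\eta),E(r))$.

(ii) $\Gamma_x(r)$ contains no nontrivial finite subgroup.
\end{lem}
\Pf To each $k$-simplex $\tau$ of $\N E(r)$ with first vertex $x$, $k\leq n+1$, we assign a map $h_\tau:\Delta^k\ra W_x$. For $k=0$ its value is $1_x$. For $k\geq1$ we require it to take values in $W_x(R_k)$, and to equal $\alpha_{01}h_{\partial_0\tau}$ on the $0$-th face and $h_{\partial_i\tau}$ on the $i$-th face, $i\geq1$. By associativity these prescriptions fit together to a map $\partial\Delta^k\ra W_x(R_{k-1}+r)$, and by (C) this map extends. So the $h_\tau$ exist by induction.

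(i) A fine triangulation with ordered vertices makes $M$ a subcomplex of $\N E(\eta)$, the arrows being minimal geodesics. For a simplex $\tau$ of this subcomplex we may take $h_\tau$ to be the lift of $\tau$ itself. The maps $\pi_xh_\tau$ then retract the $(n+1)$-skeleton of $\N E(r)$ onto $M$. Now (i) follows by cellular approximation.

(ii) Suppose $G\subset\Gamma_x(r)$ is a subgroup of prime order $p$. It acts freely by left multiplication on the open set $\Omega=G\cdot W_x(R_{n+1})$. The nerve $\N G$ is a classifying space for $G$, and the $h_\tau$ give an equivariant map from the $(n+1)$-skeleton of its universal cover to $\Omega$. Hence the inclusion of the $(n+1)$-skeleton into $\N G$ factors up to homotopy through the $n$-manifold $\Omega/G$. This is impossible, because $H_{n+1}(G;{\bf Z}/p)\neq0$.
\qed

\begin{lem} \label{transport}
Let $E\subset E'$ be systems, $z_*$ an object of $E'$ over $x$, and $P\subset P'$ symmetric subsets of $\Gamma_x(r)$ with $(z_*,\gamma,z_*)\in E'$ for all $\gamma\in P'$. Suppose each object $z$ of $E$ has an arrow $\beta_z$ from $x$ to its underlying point such that
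\[
\beta_z\alpha\beta_{z'}^{-1}\in P\quad\mbox{and}\quad(z_*,\beta_z\alpha,z')\in E'\qquad\mbox{for all }(z,\alpha,z')\in E.
\]
Then $c(E,E')\leq c(P,P')$.
\end{lem}
\Pf The rule $\alpha_{ij}\mapsto\beta_{z_i}\alpha_{ij}\beta_{z_j}^{-1}$ defines a map $\N E\ra\N P$. Its composite with $\N P\ra\N P'\ra\N E'$ is homotopic to the inclusion. The homotopy is the usual prism, in which the $i$-th copy of $z_*$ is joined to $z_j$ by $\beta_{z_i}\alpha_{ij}$.
\qed

\medskip

The next lemma will be used twice, once for loops and once for $M$. Let $F_m$, for $m$ in an interval of integers with largest element $m_*$, be systems with the same objects. Assume that every product of three composable members of $F_m$ is a member of $F_{m+1}$. Put
\[
G_m(z)=\{\gamma\ |\ (z,\gamma,z)\in F_m\}.
\]
Let $B(z,m)$ be the restriction of $F_m$ to the objects that are joined to $z$ by a member of $F_m$.

\begin{lem} \label{cover}
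Let $E_i\subset B(z_i,m_i)$ be finitely many systems, with $m_i+2n+2\leq m_*$, and let $E$ be a system with $\N E\subset\bigcup_i\N E_i$. Suppose
\[
c(G_m(z_i),G_{m+1}(z_i))\leq C_0\qquad\mbox{for }m_i\leq m<m_i+2n+2.
\]
Then $c(E,F_{m_*})\leq C_0J$, where $J$ is the number of nonempty sets $\tau$ of at most $n+1$ indices such that the $E_i$, $i\in\tau$, have a common object.
\end{lem}
\Pf Put $E_i^0=E_i$ and $E_i^l=B(z_i,m_i+2l)$ for $1\leq l\leq n+1$. Let $E_\tau^l=\bigcap_{i\in\tau}E_i^l$. Order the indices, and let $X_p^l$ be the disjoint union of the $\N E_\tau^l$ over the sets $\tau$ of $p+1$ indices for which $E_\tau^0$ has an object. The projection $|X^0|\ra\bigcup_i\N E_i$ is a homotopy equivalence, as for any covering by subcomplexes (cf.\ \cite{se}). So $\N E\ra\N F_{m_*}$ factors up to homotopy through $|X^0|\ra|X^{n+1}|$. By Lemma~\ref{filt} it is enough to prove $c(E_\tau^l,E_\tau^{l+1})\leq C_0$ for these $\tau$ and $0\leq l\leq n$.

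Choose $i\in\tau$ with $m_i$ least, and put $m=m_i+2l$. For every $i'\in\tau$, a common object joins $z_i$ to $z_{i'}$ by a member of $F_{m_{i'}+1}$. Thus $z_i$ is an object of $E_\tau^{l+1}$. Moreover $E_\tau^{l+1}$ contains all members of $F_{m+2}$ between its objects. Since $E_\tau^l\subset B(z_i,m)$, each of its objects $z$ has an arrow $\beta_z$ with $(z_i,\beta_z,z)\in F_m$. Apply Lemma~\ref{transport} with $P=G_{m+1}(z_i)$ and $P'=G_{m+2}(z_i)$.
\qed

\sect{Local estimate for short loops}

In this section we fix $x$, and prove the following.

\begin{prop}[Local estimate] \label{local}
If $s\leq10^{-4}r$ and $L(x,100s)\leq KL(x,s)<\infty$, then
\[
c(\Gamma_x(s),\Gamma_x(100s))\leq C(n,K).
\]
\end{prop}

We regard $\Gamma_x(r)$ as a local group, a product being defined when it lies in $\Gamma_x(r)$. Following \cite{bgt}, a finite symmetric set $A$ is a {\em $K$-approximate group} if all products of $200$ of its elements are defined, and $A^2\subset XA$ for a symmetric $X\subset A^3$ with $\#X\leq K$.

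Given elements $u_1,\ldots,u_d$ and positive real numbers $N_1,\ldots,N_d$, the progression $P(u_1,\ldots,u_d;N_1,\ldots,N_d)$ is the set of values of the words in which $u_i$ and $u_i^{-1}$ together occur at most $N_i$ times, for each $i$. All these words are required to be defined. The progression is in {\em $C$-normal form} if

(N1) for $i<j$ and all choices of signs,
\[
[u_i^{\pm1},u_j^{\pm1}]\in P\Bigl(u_{j+1},\ldots,u_d;\frac{CN_{j+1}}{N_iN_j},\ldots,\frac{CN_d}{N_iN_j}\Bigr);
\]

(N2) the elements $u_1^{e_1}\cdots u_d^{e_d}$ with $|e_i|\leq N_i/C$ are distinct;

(N3) its cardinality is within a factor $C$ of $\prod_i(2\lfloor N_i\rfloor+1)$.

\medskip

We need the main theorem of \cite{bgt} (Theorem 2.10 there) only when the finite subgroup in its conclusion is trivial. By Lemma~\ref{retract}(ii) this is always so for us.

\begin{theo}[Breuillard--Green--Tao] \label{bgt}
Let $A$ be a $K$-approximate group in a local group without nontrivial finite subgroups. There is $C=C(K)$ such that $A^4$ contains a progression in $C$-normal form, with $d\leq C$ and with at least $\#A/C$ elements.
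\end{theo}

Consider such a progression, contained in $\Gamma_x(r/100)$. Give the letters $u_i^{\pm1}$ the weight $1/N_i$, and give a word the sum of the weights of its letters. For $t\leq1$ let $Q_t$ be the set of values of words of weight $\leq t$. These are symmetric subsets of the progression, and $Q_tQ_{t'}\subset Q_{t+t'}$. For $t\leq1/C$, (N2) gives $\#Q_t\geq\prod_i(2\lfloor tN_i/d\rfloor+1)$. Hence by (N3)
\be \label{size}
\#Q_t\geq c(t,C)\,\#P(u_1,\ldots,u_d;N_1,\ldots,N_d),\qquad c(t,C)>0.
\ee

\begin{lem} \label{nil}
There are $0<\delta<\delta'\leq1$, depending only on $n$ and $C$, such that $c(Q_\delta,Q_{\delta'})\leq2^d$.
\end{lem}
\Pf Put $\epsilon=2^{-C}/(10C^2)$. Let $Q_t^i$ be defined like $Q_t$, using only the letters $u_i^{\pm1},\ldots,u_d^{\pm1}$. Thus $Q_t^{d+1}=\{1\}$.

We first collect letters, as in \cite[Appendix C]{bgt}. Take a word in $u_i^{\pm1},\ldots,u_d^{\pm1}$ of weight $t\leq1/(10C^2)$, and move the letters $u_i^{\pm1}$ to the left one at a time. By (N1), passing a letter $u_j^{\pm1}$ inserts a word in later letters of weight $\leq C^2/(N_iN_j)$. So moving one letter $u_i^{\pm1}$ multiplies the total weight of the letters with index $>i$ by at most $1+C^2/N_i$. There are at most $tN_i$ letters to move, and $e^{C^2t}\leq2$. All intermediate words have weight $\leq3t<1$ and are defined. Therefore the value of the word lies in
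\be \label{collect}
u_i^e\,Q_{2t}^{i+1},\qquad e=\mbox{the exponent sum of $u_i$ in the word}.
\ee
If $t\leq\epsilon$ we can iterate, and the value becomes $u_i^eu_{i+1}^{e_{i+1}}\cdots u_d^{e_d}$ with all exponents in the range of (N2). So $e$ depends only on the value. We obtain a function $\phi:Q_\epsilon^i\ra{\bf Z}$ with $\phi(gg')=\phi(g)+\phi(g')$ for $g,g'\in Q^i_{\epsilon/2}$, and with $|\phi|\leq tN_i$ on $Q_t^i$.

Put $\Lambda_{d+1}=1$ and $\Lambda_i=(6\Lambda_{i+1})^{n+1}$. We prove by downward induction on $i$ that
\be \label{ind}
c(Q_t^i,Q_{\Lambda_it}^i)\leq2^{d+1-i}\qquad\mbox{whenever }\Lambda_it\leq\epsilon/2.
\ee
The case $i=1$ gives the lemma. The case $i=d+1$ holds because $\N\{1\}$ is contractible.

Let $i\leq d$ and $h=\lfloor tN_i\rfloor$. If $h=0$, then $Q_t^i=Q_t^{i+1}$ and the induction hypothesis applies directly. Suppose $h\geq1$, and put $t_l=(6\Lambda_{i+1})^lt$ for $0\leq l\leq n+1$. For $p=0,1$ let $H_p^l$ be the system whose objects are the integers in $[-h,h-p]$, all lying over $x$, and whose members are the triples $(m,g,m')$ with $g\in Q_{t_l}^i$ and $\phi(g)=m'-m$. Define a semi-simplicial complex $X^l$ by $X_p^l=\N H_p^l$ for $p=0,1$, and $X_p^l=\emptyset$ for $p\geq2$. The two face maps send an object $m$ to $m$ and to $m+1$.

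The space $|X^l|$ projects to $\N Q_{t_l}^i$. Over a simplex $(g_{jk})$ it is the product of that simplex with the interval of real labelings $m_j\in[-h,h]$ of the vertices satisfying $m_k-m_j=\phi(g_{jk})$. For $l=0$ the projection has a section: at the point with barycentric coordinates $(\theta_k)$ take $m_j=\sum_k\theta_k\phi(g_{kj})$. Hence $\N Q_t^i\ra\N Q_{\Lambda_it}^i$ factors through $|X^0|\ra|X^{n+1}|$.

Now apply Lemma~\ref{transport} to $H_p^l\subset H_p^{l+1}$, with $z_*=0$ and $\beta_m=u_i^m$. For a member $(m,g,m')$, the element $u_i^mg$ lies in $Q^i_{2t_l}$ and has $\phi=m'$. The element $u_i^mgu_i^{-m'}$ has weight $\leq3t_l$ and exponent sum zero, so it lies in $Q_{6t_l}^{i+1}$ by (\ref{collect}). Thus
\[
c(H_p^l,H_p^{l+1})\leq c(Q_{6t_l}^{i+1},Q_{t_{l+1}}^{i+1})\leq2^{d-i}.
\]
Lemma~\ref{filt} gives (\ref{ind}).
\qed

\medskip

From now on assume the hypotheses of Proposition~\ref{local} and put $A=\Gamma_x(s)$. {\em Bounded} will mean bounded in terms of $n$ and $K$. A symmetric set $T\subset A^{16}$ is {\em large} if $\#A/\#T$ is bounded. We use Ruzsa's covering argument:
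\be \label{ruzsa}
\mbox{if $T$ is large and $Y\subset A^{16}$, then $Y\subset XT^2$ with $X\subset Y$ and $\#X$ bounded.}
\ee
Indeed, take a maximal family of disjoint translates $yT$, $y\in Y$. They lie in $A^{32}$, which has at most $K\#A$ elements.

\begin{lem} \label{chain}
Let $m_*=2+(n+1)(2n+3)$. There are large sets $P_m\subset P_m'\subset A^{16}$, $0\leq m\leq m_*$, such that $c(P_m,P_m')$ is bounded and
\be \label{normal}
a^{-1}(P_m')^3a\subset P_{m+1}\qquad\mbox{for all }a\in A,\ m<m_*.
\ee
\end{lem}
\Pf Let $T\subset A^2$ be large. By (\ref{ruzsa}) with $Y=T^4$, the set $T^2$ is an approximate group with bounded constant. Theorem~\ref{bgt}, Lemma~\ref{nil} and (\ref{size}) give large sets $Q_\delta\subset Q_{\delta'}\subset T^8$ with $c(Q_\delta,Q_{\delta'})$ bounded. The set $S=Q_{\delta/200}$ is large too.

We claim that there is a large $T'\subset A^2$ with $a^{-1}(T')^{24}a\subset Q_\delta$ for all $a\in A$. By (\ref{ruzsa}) we have $A\subset XS^2$ and $A^2\subset X'S^2$, with $X\subset A$, and with $X,X'$ of bounded size. For $b\in A$ choose a function $f_b:X\ra X'$ such that $by\in f_b(y)S^2$ for all $y\in X$. There are boundedly many such functions, so $f_b$ is the same for all $b$ in a set $A_0\subset A$ with $\#A/\#A_0$ bounded. Put $T'=A_0^{-1}A_0$. Then $T'$ is large, and $y^{-1}T'y\subset S^4$ for $y\in X$. Hence $a^{-1}T'a\subset S^8$ for $a\in A$. Since $S^{192}\subset Q_\delta$, the claim follows.

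Start with $T=A$, and let $(P_{m_*},P_{m_*}')=(Q_\delta,Q_{\delta'})$. Repeat with $T'$ in place of $T$ to get $P_{m_*-1}\subset P_{m_*-1}'\subset(T')^8$, and so on. The number of steps depends only on $n$.
\qed

\medskip

\noindent {\em Proof of Proposition~\ref{local}.} For $p\geq0$ define systems $F_m^p$ as follows. The objects are the $p$-simplices $a=(a_{ij})$ of $\N A$, all lying over $x$. A triple $(a,g,a')$ is a member if
\[
g_i:=a_{i0}\,g\,a_{0i}'\in P_m\qquad\mbox{for }0\leq i\leq p.
\]
Equivalently, a member is a tuple $(g_0,\ldots,g_p)$ in $P_m$ with $g_ia_{ij}'=a_{ij}g_j$. Tuples multiply coordinatewise, so by (\ref{normal}) a product of three members of $F_m^p$ lies in $F_{m+1}^p$. Deleting an index defines face maps $\N F_m^p\ra\N F_m^{p-1}$.

Fix $p\leq n$. By (\ref{normal}), every object $a$ satisfies
\[
G_m(a)\subset P_m\subset P_m'\subset G_{m+1}(a),
\]
so $c(G_m(a),G_{m+1}(a))$ is bounded. Cover $A$ by boundedly many left translates of $P_0^2$. If $a_{0i}$ and $a_{0i}'$ lie in a common translate for each $i$, then $(a,1,a')\in F_2^p$, because $P_0^4\subset P_2$. So there is a bounded set of objects $z$ such that every object is joined to one of them in $F_2^p$. For $m\geq2$ the nerves of the corresponding systems $B(z,m+1)$ cover $\N F_m^p$. By Lemma~\ref{cover},
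\[
c(F_m^p,F_{m+2n+3}^p)\ \mbox{ is bounded for }\ 2\leq m\leq m_*-2n-3.
\]
Put $X_p^l=\N F_{2+l(2n+3)}^p$. Lemma~\ref{filt} shows that $c(|X^0|\ra|X^{n+1}|)$ is bounded.

It remains to factor the inclusion $\N A\ra\N\Gamma_x(100s)$ through this map. The vertices of $X_p^0$ are the $p$-simplices of $\N A$, which gives a map $\N A\ra|X^0|$. A $q$-simplex of $X_p^{n+1}$ consists of objects $a^0,\ldots,a^q$ and tuples $(g_i^{kl})$, $0\leq k,l\leq q$. Join the vertex $(i,k)$ of $\Delta^p\times\Delta^q$ to the vertex $(j,l)$ by the arrow $a_{ij}^kg_j^{kl}\in A^{17}$. These arrows satisfy the cocycle identity, since $g_i^{kl}a_{ij}^l=a_{ij}^kg_j^{kl}$. The standard triangulation of $\Delta^p\times\Delta^q$ therefore maps to $\N A^{17}$, compatibly with faces in both directions. This defines $|X^{n+1}|\ra\N A^{17}\subset\N\Gamma_x(100s)$, and the composite from $\N A$ is the inclusion.
\qed

\sect{Uniform estimate of the number of cells}

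Let $\mu$ be a measure on $M$ with a positive measurable density. Lifting the density by $\pi_x$ gives a measure on $W_x$, also written $\mu$, and left multiplication preserves these measures. We record three inequalities:
\be \label{i1}
L(y,s)\leq L(x,s+2d(x,y))\qquad\mbox{if }s+2d(x,y)\leq r,
\ee
\be \label{i2}
\mu(W_x(s))\leq\int_{B_x(s)}L(y,2s)\,d\mu(y)\qquad\mbox{if }2s\leq r,
\ee
\be \label{i3}
\int_{B_x(\rho)}L(y,s)\,d\mu(y)\leq\mu(W_x(\rho+s))\qquad\mbox{if }\rho+s\leq R/3,\ s\leq r.
\ee
For (\ref{i1}), conjugate by a minimal geodesic. This also shows that $L(\cdot,s)$ is lower semicontinuous. For the other two, note that $\mu(W_x(s))$ is the integral over $y$ of the number of arrows from $x$ to $y$ of length $<s$. If $\alpha$ is a shortest arrow from $x$ to $y$, use the injections $\beta\mapsto\alpha^{-1}\beta$ and $\gamma\mapsto\alpha\gamma$ respectively.

All the results of \S1 will follow from the next theorem.

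\begin{theo} \label{general}
Assume (C), and suppose that
\be \label{lower}
\mu(W_x(s))\geq(s/r)^n\qquad\mbox{for all }x\in M,\ 0<s\leq r.
\ee
Put $\sigma_\mu=\int_ML(x,r)\,d\mu$ and $v=\sup_x\mu(W_x(r/2))$. Then $v\leq\sigma_\mu$, and
\[
\cells(M)\leq C(n)\,\sigma_\mu\log^n(2+v).
\]
\end{theo}

The first assertion is (\ref{i2}). For the second, rescale so that $r=1$, and assume $\sigma_\mu<\infty$.

We begin by choosing a scale at each point. Put
\[
s_j=100^{-j-2},\qquad\rho_j=s_{j+2n+2}\qquad(j\geq0).
\]
The function $L(\cdot,s_0)$ is bounded on $M$. Indeed, for a small $\eta$ independent of $x$, the $\eta$-balls about the points of $\Gamma_x(s_0)$ are disjoint, so $L(x,s_0)\leq v\eta^{-n}$. Define the {\em level} of $x$ to be the least $j\geq0$ that minimizes
\[
100^{(n+1)j}L(x,s_j).
\]
Since $L\geq1$, the minimum exists and only finitely many levels occur. Let $M_j$ be the set of points of level $j$. For $x\in M_j$, comparison with $j+2n+2$ and with $0$ gives
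\be \label{doubling}
L(x,s_j)\leq K\,L(x,\rho_j),\qquad K=100^{(n+1)(2n+2)},
\ee
\be \label{gain}
L(x,s_j)\leq100^{-(n+1)j}L(x,s_0).
\ee
The first inequality lets us use the local estimate. The second pays for working at a small scale.

\begin{lem} \label{random}
There is a finite covering of $M$ by sets $\Pi_x$, indexed by certain points $x$, with the following properties.

(i) $\Pi_x\subset B_x(\rho_j/2)$, where $j$ is the level of $x$.

(ii) For small $\eta>0$ let $U_x$ be the $\eta$-neighborhood of $\Pi_x$. The number of nonempty sets of at most $n+1$ indices for which the $U_x$ have a common point is at most $C(n)\sigma_\mu\log^n(2+v)$.
\end{lem}
\Pf Choose a maximal $(\rho_j/4)$-separated subset of each $M_j$, and call its points the {\em centers} of level $j$. A ball $B_z(\rho_j)$ contains at most $v(8/\rho_j)^n$ centers of level $j$. To see this, lift them to $W_z(\rho_j)$ and apply (\ref{lower}) to the disjoint balls of radius $\rho_j/8$ about the lifts. Let $k_j$ be the least positive integer with
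\[
2^{k_j}\geq2^{j+1}v(8/\rho_j)^n,
\]
and put $\epsilon_j=\rho_j/(16k_j)$. Then $k_j\leq C(n)(j+1)\log(2+v)$, and $\epsilon_j$ decreases with $j$. Let $\eta$ be smaller than every $\epsilon_j$ with $M_j\neq\emptyset$.

Order the centers so that the level is nondecreasing. Give them independent random variables $\xi_x\in\{0,1,2,\ldots\}$ with ${\rm Prob}(\xi_x\geq t)=2^{-t}$ for integers $t\geq0$. To a center $x$ of level $j$ attach the ball about $x$ of radius
\[
\rho_j/4+4\epsilon_j\min\{\xi_x,k_j\}\leq\rho_j/2.
\]
These balls cover $M$. Let $\Pi_x$ be the ball attached to $x$ minus all the earlier balls. Then (i) holds.

Let $Z_j$ be a maximal $\epsilon_j$-separated subset of the $\rho_j$-neighborhood of $M_j$. For $z\in Z_j$ let $\nu_z$ be the number of sets $\Pi_x$ of level $\leq j$ which meet $B_z(2\epsilon_j)$. Suppose some of the $U_x$ have a common point $y$, and let $j$ be their largest level. Then $y$ is within $\rho_j$ of $M_j$, and so within $\epsilon_j$ of some $z\in Z_j$. All the corresponding $\Pi_x$ meet $B_z(2\epsilon_j)$. Hence the number in (ii) is at most
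\be \label{sum}
\sum_j\sum_{z\in Z_j}\nu_z^{n+1}.
\ee

We first estimate $\#Z_j$. If $y$ is within $2\rho_j$ of a point $x\in M_j$, then (\ref{i1}) and (\ref{gain}) give
\[
L(y,\epsilon_j)\leq L(x,s_j)\leq100^{-(n+1)j}L(x,s_0)\leq100^{-(n+1)j}L(y,1).
\]
Apply (\ref{lower}) and (\ref{i2}) to the disjoint balls $B_z(\epsilon_j/2)$, $z\in Z_j$. This yields $(\epsilon_j/2)^n\,\#Z_j\leq100^{-(n+1)j}\sigma_\mu$, and therefore
\be \label{net}
\#Z_j\leq C(n)\,(j+1)^n100^{-j}\,\sigma_\mu\log^n(2+v).
\ee

Next we show that $\nu_z^{n+1}$ has expectation at most $C(n)$. Fix $z\in Z_j$ and put $B=B_z(2\epsilon_j)$. For a center $x$ of level $i\leq j$, let $t_x\geq0$ be the least integer such that $B_x(\rho_i/4+4\epsilon_it_x)$ meets $B$. This number is not random. If $\Pi_x$ meets $B$, then $t_x\leq k_i$ and $\xi_x\geq t_x$. There are two kinds of centers to count.

Consider first those with $t_x<k_i$. If $\xi_x>t_x$, the ball attached to $x$ contains $B$, because $\epsilon_j\leq\epsilon_i$. In that case no later set $\Pi_{x'}$ meets $B$. Condition on the set of centers of this kind with $\xi_x\geq t_x$. For these centers the events $\xi_x=t_x$ are independent and have probability $1/2$. If more than $t$ centers of this kind contribute to $\nu_z$, then the first $t$ of these events all occur. This has probability at most $2^{-t}$.

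The centers with $t_x=k_i$ lie in $B_z(\rho_i)$. Each satisfies $\xi_x\geq t_x$ with probability $2^{-k_i}$. By the choice of $k_i$, the sum of these probabilities over all levels is at most $\sum_i2^{-i-1}\leq1$. By independence, the probability that at least $t$ of these events occur is at most $1/t!$.

So $\nu_z$ is a sum of two variables with uniformly exponential tails, and its $(n+1)$-st moment is at most $C(n)$. By (\ref{net}), the expectation of (\ref{sum}) is at most $C(n)\sigma_\mu\log^n(2+v)$. Some choice of the $\xi_x$ does at least as well.
\qed

\medskip

\noindent {\em Proof of Theorem~\ref{general}.} We apply Lemma~\ref{cover} to the systems $F_m=E(100^m)$, $m\leq0$. For a center $x$ of level $j$, define $m_x$ by $100^{m_x}=\rho_j$, and let $E_x$ be the restriction of $E(\eta)$ to $U_x$. For small $\eta$ we have $E_x\subset B(x,m_x)$. If the first vertex of a simplex of $\N E(\eta)$ lies in $\Pi_x$, then the simplex lies in $\N E_x$. So the $\N E_x$ cover $\N E(\eta)$.

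Let $m_x\leq m<m_x+2n+2$ and $s=100^m$. Then $\rho_j\leq s$ and $100s\leq s_j$, so $L(x,100s)\leq KL(x,s)$ by (\ref{doubling}). Here $K$ depends only on $n$. Proposition~\ref{local} gives
\[
c(G_m(x),G_{m+1}(x))=c(\Gamma_x(s),\Gamma_x(100s))\leq C(n).
\]
By Lemmas~\ref{cover} and \ref{random}, $c(E(\eta),E(1))\leq C(n)\sigma_\mu\log^n(2+v)$. Lemma~\ref{retract}(i) finishes the proof.
\qed

\sect{Proofs of the theorems and examples}

\noindent {\em Proof of Theorem~\ref{main}.} Let $W_x$ be the ball of radius $r_0$ in $T_xM$ with the pulled back metric, and let $\pi_x=\exp_x$. This is an unwinding of size $R=r_0$. Property (U1) follows from the Gauss lemma. For (U2), replace initial segments of $b$ by radial geodesics. This deforms $b$ to the geodesic determined by $[b]$, with fixed endpoints and without increasing length. So if $[b]=[b']$, then $ab$ and $ab'$ are homotopic through paths of length $<r_0$, and the homotopy lifts.

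Each $W_x(s)$ is a Euclidean ball in $T_xM$, hence contractible. Thus (C) holds with $r=r_0/(10(n+2))$ and $R_k=kr$.

For the volume we use Croke's isoperimetric inequality \cite[Theorem 11]{cr}. It implies that a compact Riemannian manifold $\Omega$ with boundary, in which all geodesics minimize until they reach the boundary, satisfies $\vol(\partial\Omega)^n\geq c(n)\vol(\Omega)^{n-1}$. Let $s\leq r$. A geodesic of length $\leq3s$ starting at $\beta\in W_x(s)$ is the image of a radial geodesic under left multiplication by $\beta$, and so it minimizes. Hence Croke's inequality applies to the closure of $W_x(s)$. Integrating in $s$, as in \cite[Proposition 14]{cr}, gives
\be \label{croke}
\vol(W_x(s))\geq c_1(n)s^n\qquad(s\leq r).
\ee
So (\ref{lower}) holds for $\mu=\vol/(c_1r^n)$. We have $v\leq\sigma_\mu\leq C(n)\sigma$, and Theorem~\ref{general} gives (\ref{est}).
\qed

\medskip

\noindent {\em Proof of Theorem~\ref{volume}.} Keep the same $r$ and $\mu$, and put $\rho=r_0/10$. Then $v\leq C(n)V$. Applying (\ref{i3}) to each of the $N$ balls gives $\sigma_\mu\leq C(n)NV$. The first assertion follows from Theorem~\ref{general}.

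A $\rho$-separated subset of $B_x(2\rho)$ lifts to $W_x(2\rho)$, and the $r$-balls about the lifts are disjoint. By (\ref{croke}) it has at most $C(n)V$ points. So every ball of radius $2\rho$ is covered by $C(n)V$ balls of radius $\rho$. By induction on $k$, a ball of radius $(k+1)\rho$ is covered by $(C(n)V)^k$ balls of radius $\rho$. Taking $k=\lfloor D/\rho\rfloor$ gives the second assertion.
\qed

\medskip

\noindent {\em Proof of Corollary~\ref{ricci}.} Use Theorem~\ref{volume} with $\rho$ in place of $r_0$. Bishop's comparison for the Jacobian of $\exp_x$ holds up to the first conjugate point, so we can take $V=C(n)$. The Bishop--Gromov inequality gives $N\leq1+V_H(D)/V_H(\rho/20)$.
\qed

\medskip

\noindent {\em Proof of Theorem~\ref{noconj}.} In case (a) let $W_x$ be the universal cover of $M$, based at a lift of $x$, with $R=\infty$ and $r=1$. It is contractible and has a compact quotient, so radii as in (C) exist.

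In case (b) let $W_x$ be the universal cover of $B_x(1)$, and put $R=\varphi(1/2)$. Property (U1) is clear. In (U2), let $a$ go from $x$ to $y$. The lifts of $b$ and $b'$ form a loop in $W_y(R)$, which contracts in $W_y(1/2)$. Hence $b$ and $b'$ are homotopic in $B_y(1/2)\subset B_x(1)$, and $[ab]=[ab']$. Condition (C) holds with
\[
R_{n+1}=R/20,\qquad R_k=\varphi(R_{k+1})/2\ \ (k=n,\ldots,1),\qquad r=\varphi(R_1).
\]

In both cases $r\leq1$, and the Bishop--Gromov inequality holds in $W_x$ up to radius $3r$. Put $w(x)=\vol(W_x(r))$. This function is lower semicontinuous. If $d(x,y)<2r$, then $W_y(r)$ embeds in $W_x(3r)$, so $w(y)\leq C(n)w(x)$, and likewise with $x$ and $y$ exchanged. Give $\mu$ the density $C_1/w$. For a suitable $C_1=C_1(n)$, volume comparison yields (\ref{lower}) and $\mu(W_x(2r))\leq C(n)$. So $v\leq C(n)$. Since $M$ is covered by $C(n)r^{-n}e^{(n-1)D}$ balls of radius $r$, (\ref{i3}) gives $\sigma_\mu\leq C(n)r^{-n}e^{(n-1)D}$. Now apply Theorem~\ref{general}.
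\qed

\medskip

Finally we justify the remark after Theorem~\ref{main}. Buser and Sarnak \cite{bs} constructed closed orientable hyperbolic surfaces $\Sigma_g$, of arbitrarily large genus $g$, with systole at least $\frac43\log g-{\rm const}$. Take $g$ large and $r_0=\log g$. For even $n$ let $M$ be the product of $n/2$ copies of $\Sigma_g$. It has no conjugate points and no nonconstant geodesic loop shorter than $r_0$. Hence
\[
\sigma=\frac{(4\pi(g-1))^{n/2}}{\log^ng},\qquad\sum_ib^i(M;F)=(2g+2)^{n/2}\geq c(n)\,\sigma\log^n\sigma.
\]
For odd $n$, multiply the example of dimension $n-1$ by a circle of length $r_0$. This leaves $\sigma$ unchanged and doubles the total Betti number, which is then at least $c(n)\sigma\log^{n-1}\sigma$.

\end{document}
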